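\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\vol}{Vol}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{The Horowitz-Myers conjecture in arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent The Horowitz-Myers conjecture predicts that a slice of an AdS soliton has the least mass among all $n$-manifolds with scalar curvature $R\ge -n(n-1)$ and a given flat torus at conformal infinity. Brendle and Hung proved this for $3\le n\le 7$ when $n-2$ of the angular coordinates at infinity extend over the bulk. We prove the conjecture in these dimensions with no hypothesis on the bulk topology, on spin structures, or on the shape of the torus, and we allow horizons. This includes the four-dimensional Riemannian problem originally posed by Horowitz and Myers. The mass bound follows from a sharp estimate for the boundary mean curvature of any compact manifold whose boundary maps with nonzero degree to a manifold of nonpositive curvature. In place of minimal slicing or spinors, the proof couples a regularized mean curvature flow to a second equation, which makes the track of the flow positively curved in a spectral sense.
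\end{abstract}

\maketitle

\section{Introduction}

\noindent If the AdS/CFT correspondence survives the loss of supersymmetry, then the Casimir energy of a field theory on a flat torus should be the least energy available to a bulk geometry with that torus at infinity. Horowitz and Myers \cite{HM} proposed that the minimum is attained by the AdS soliton. Its time-symmetric slices, called \emph{Horowitz-Myers geons} in \cite{Woolgar}, are metrics on $\R^2\times T^{n-2}$ with scalar curvature $-n(n-1)$ and negative mass. The field theory specifies the torus but not the manifold that fills it, so the inequality ought to hold for every bulk topology. The Riemannian conjecture is posed in this generality by Woolgar. The version in \cite{HM} has $n=4$ and no inner boundary.

\begin{conjecture}[{\cite{HM}, \cite[Conjecture 1.1]{Woolgar}}]\label{conj}
Suppose that $(M,g)$ is complete and asymptotically Poincar\'e-Einstein, that its conformal infinity is a flat torus, and that its boundary, if any, is compact and totally geodesic. If $R_g\ge -n(n-1)$, then the mass of $g$ is at least that of the lightest geon with the same conformal infinity.
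\end{conjecture}

Woolgar \cite{Woolgar} studied the minimizers on the assumption that the conjecture holds. Multiply warped products were treated in \cite{BCHMN}. The main advance is due to Brendle and Hung, who proved the inequality \cite{BH1} and its rigidity \cite{BH2} for $3\le n\le7$, provided that a projection $T^{n-1}\to T^{n-2}$ at infinity extends to a map $M\to T^{n-2}$. Y.~Wang \cite{WangY} deduced a total mean curvature bound for metrics on $B^2\times T^{n-2}$. The extension hypothesis supplies the homology classes in which Brendle and Hung minimize area. For orientable $3$-manifolds it holds for a suitable projection, but for $n\ge4$ it is a real restriction. For instance, surgery on circles turns $\R^2\times T^{n-2}$ into a simply connected manifold, which need not be spin after a further connected sum. For general fill-ins there are total mean curvature bounds \cite{Baer,FHH}, but they do not have the sharp constant needed here.

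We remove the topological hypothesis. The asymptotics and the mass are recalled in Section 2.1.

\begin{theorem}\label{mass}
Let $3\le n\le 7$. Let $(M,g)$ be a complete, connected, asymptotically Poincar\'e-Einstein $n$-manifold with $R_g\ge-n(n-1)$ and with compact, totally geodesic, possibly empty boundary. Suppose that its conformal infinity is a closed connected flat manifold with metric $\gamma$, whose shortest closed geodesic has length $\sigma$. Then
\begin{equation}\label{massbound}
m[g]\ \ge\ -\Big(\frac{4\pi}{n\sigma}\Big)^n\vol(\gamma)\ .
\end{equation}
In particular, Conjecture \ref{conj} is true for $3\le n\le7$.
\end{theorem}

As in \cite{BH1}, the mass bound comes from an inequality for compact manifolds. Define $\Psi:[0,\infty)\to[n-1,\infty)$ parametrically by
\begin{equation}\label{Psi}
k=\frac{n(1-F^2)^{1/n}}{2F}\ ,\qquad \Psi(k)=\frac{(n-2)F}{2}+\frac{n}{2F}\ ,\qquad 0<F\le1\ .
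\end{equation}
We write $\|\cdot\|$ for the operator norm. The mean curvature $H_{\partial M}$ is positive for a Euclidean ball.

\begin{theorem}\label{main}
Let $3\le n\le7$, and let $(M,g)$ be a compact, connected, oriented $n$-manifold with boundary, with $R_g\ge-n(n-1)$. Let $X$ be a closed, connected, oriented $(n-1)$-manifold of nonpositive sectional curvature, with no closed geodesic shorter than $2\pi$. If $\Theta_0:\partial M\to X$ is a smooth map of nonzero degree, then
\[
\min_{\partial M}H_{\partial M}\ \le\ \Psi\big(\max_{\partial M}\|d\Theta_0\|\big)\ .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $M$ be as in Theorem \ref{main}. Suppose that $\partial M$ is connected, has nonpositive sectional curvature, and has shortest closed geodesic of length $\sigma$. Then $\min H_{\partial M}\le\Psi(2\pi/\sigma)$. If $R_g\ge0$, then $\min H_{\partial M}\le 2\pi/\sigma$.
\end{corollary}

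These bounds are attained by tubes about the core of a geon and by flat products $B^2\times T^{n-2}$, respectively, when the remaining circles are long enough.

We describe the idea informally. If Theorem \ref{main} failed, we would sweep $M$ by hypersurfaces, carrying along a map $\Theta$ with $H>\Psi(\|d\Theta\|)$. This would extend $\Theta_0$ over $M$, which its degree forbids. Two motions are available. Mean curvature flow, with $\Theta$ evolving by the heat flow, preserves the inequality for a short time. Since $\int H\,ds=2\pi$ around a neck $S^1\times\R^{n-2}$, the loops that pinch off are too short to be essential in $X$. Secondly, a hypersurface which maps to $X$ with nonzero degree cannot have positive scalar curvature. The resulting instability lets us push it inward with no loss, but this motion forms creases. We add a small multiple of the first motion to the second, and we solve an elliptic version of the combined problem.

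Several ingredients are borrowed. The function $F$ in \eqref{Psi} and the passage from mean curvature to mass are from \cite{BH1}. Elliptic regularization is due to Evans and Spruck \cite{ES} and Ilmanen \cite{Ilmanen2}. Our scalar curvature computation follows the one for Jang's equation in \cite{SY2}. Control of $\|d\Theta\|$ along a heat flow coupled to a geometric flow appears, for Ricci flow, in Lee and Tam \cite{LT}. We rely on White's description of mean convex singularities \cite{White1,White2}, and our simplicial argument resembles one in \cite{White3}.

Section 2 collects background. In Section 3 we introduce the elliptic system and show that scalar curvature obstructs the extension of $\Theta_0$ along its solutions. In Section 4 we show that $\Theta_0$ extends nevertheless, and we prove the theorems. Section 5 discusses what remains open. An Appendix contains the existence proof and a band estimate.

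\section{Background}

\subsection{The Wang mass}
We use the asymptotics of \cite[Section 2]{Woolgar}. Outside a compact set $g=x^{-2}(dx^2\oplus h_x)$, where
\begin{equation}\label{APE}
h_x=\gamma+\frac{x^{n-1}}{n-1}\,\theta+\frac{x^n}{n}\,\kappa+{\mathcal O}(x^{n+1})\ ,\qquad \tr_\gamma\theta=0\ .
\end{equation}
Here $\theta$ and $\kappa$ are smooth, and the remainder keeps its order when $x\partial_x$ or a tangential derivative is applied once. The \emph{mass aspect} is $\mu=\tr_\gamma\kappa$, and the \emph{mass} is $m[g]=\int\mu\,dV(\gamma)$.

\subsection{Geons and the function $\Psi$}
The geon metric is
\[
d\rho^2+\Big(\cosh\frac{n\rho}2\Big)^{4/n}\Big[F^2d\xi^2+g_{T^{n-2}}\Big]\ ,\qquad F=\tanh\frac{n\rho}2\ ,\qquad \xi\in\R/\tfrac{4\pi}{n}{\mathbb Z}\ .
\]
It has $\mu=-1$. By scaling, a geon whose contractible circle has length $\sigma$ at infinity has $\mu=-(4\pi/n\sigma)^n$. So for a torus, the right side of \eqref{massbound} is the mass of the lightest geon.

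On a level set of $\rho$, the $\xi$-circles have length $2\pi/k$ and the mean curvature is $\Psi(k)$, as in \eqref{Psi}. Put $p=n(1-F^2)/2F$. Direct computation gives $\Psi'(k)=(1-F^2)^{(n-1)/n}$ and
\begin{equation}\label{Psiid}
k\Psi'(k)=p\ ,\qquad \Psi=(n-1)F+p\ ,\qquad \Psi^2+2F\Psi-(n-1)F^2-p^2-2Fp=n(n-1)\ .
\end{equation}
Thus $\Psi$ is increasing and convex, and $p$ increases with $k$. Moreover $\Psi(k)\ge k$, with $\Psi(k)/k\to1$ as $k\to\infty$, and
\begin{equation}\label{Psismall}
\Psi(k)=n-1+\tfrac12(2k/n)^n+o(k^n)\qquad\text{as }k\to0\ .
\end{equation}

\subsection{Graphs}
Let $N\subset M\times\R$ be the graph of a function $w$, with induced metric $g_N$. We identify functions on $N$ with functions on $M$. The operators $\nabla$, $\Delta$, $\dv$ refer to $g_N$ unless they are marked with $g$, while $R$ and $\ric$ refer to $M\times\R$. Let $z$ be the coordinate on $\R$ and $\nu$ the upward unit normal. Put $V=\langle\nu,\partial_z\rangle$ and $Y=\nabla w=\partial_z-V\nu$. Let $A$ be the second fundamental form, with largest eigenvalue $A_{\max}$ and trace $H=-\dv_g(V\nabla^gw)$. Then
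\begin{equation}\label{graph}
|Y|^2=1-V^2\ ,\quad \nabla^2w=-VA\ ,\quad Y(V)=A(Y,Y)\ ,\quad \Delta V=Y(H)-\big(|A|^2+\ric(\nu,\nu)\big)V\ .
\end{equation}
For a function $\psi$ on $M$ and any coefficient $a$ we have
\begin{equation}\label{ambient}
\Delta\psi-aY(\psi)=\tr_N\nabla^gd\psi+(aV-H)\,d\psi(\nu)\ .
\end{equation}
The same formula holds for maps, with $\Delta\psi$ the tension field.

\subsection{Mean convex flows}
A compact set $K$, not necessarily smooth, is \emph{mean convex} if its level set flow $K_t$ lies in the interior of $K$ for all $t>0$. We use the following results of White; see \cite{White1}, \cite[Theorem 1 and its corollary]{White2}, and also \cite[Appendix B]{White4}.

\begin{theorem}[White]\label{white}
Let $K$ be a compact mean convex set in a Riemannian manifold of dimension $n\le7$. Let $t_*>0$ and $r_i\to0$, and let $x_i$ be a convergent sequence of points. Rescale the spacetime track of the flow parabolically by $1/r_i$ about $(x_i,t_*)$. Along a subsequence, the tracks and their boundaries converge in the local Hausdorff sense. If the limit is neither empty nor all of spacetime, then its time slices $K'_s\subset\R^n$ are convex, and none of them is $\R^n$, a hyperplane, or a slab between parallel hyperplanes. Before the extinction time, $\partial K'_s$ is a smooth mean curvature flow and the convergence is smooth.
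\end{theorem}

Let $K'$ be a closed convex set which is not $\R^n$, a hyperplane or a slab. Then its complement is connected. The complement is simply connected unless $K'=\R^{n-2}\times D$ with $D\subset\R^2$ compact, in which case its fundamental group is generated by a circle around $D$.

\subsection{Bands}
The next lemma is a spectral form of Gromov's band inequality \cite{Gromov}. We include the proof in the Appendix.

\begin{lemma}\label{band}
For each $\epsilon>0$ there is $L(\epsilon)$ with the following property. Let $B$ be a compact oriented Riemannian manifold of dimension $3\le n\le7$, with $\partial B=\partial_-B\sqcup\partial_+B$. Suppose that there is a map from $B$ to a closed oriented $(n-1)$-manifold of nonpositive sectional curvature which has nonzero degree on $\partial_-B$. If $\int(4|\nabla\psi|^2+R_B\psi^2)\ge\epsilon\int\psi^2$ for all $\psi$ vanishing on $\partial B$, then $\dist(\partial_-B,\partial_+B)\le L(\epsilon)$.
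\end{lemma}

\section{An elliptic system}

\subsection{The equations}
From here through Section 4.3 we suppose that Theorem \ref{main} is false. After dilating $X$ slightly, we may assume that noncontractible loops in $X$ have length at least $\ell>2\pi$. Fix $\beta>0$ and constants $c,H_1,H_2$ with
\[
\max\|d\Theta_0\|<c\ ,\qquad \Psi(c)+\beta<H_1<H_2<\min H_{\partial M}\ .
\]
The letter $C$ denotes constants which depend only on these data. There are four more parameters, chosen in this order: $\lambda$ large, $\tau$ small, $\eta$ small, and $\alpha$ large. In particular we require
\begin{equation}\label{tau}
H_1e^{-4\lambda\tau}\ge\Psi(c)+\beta\ ,\qquad e^{3\lambda\tau}<\min\{2,\ell/2\pi\}\ ,\qquad 6\sqrt\eta<\tau\ .
\end{equation}

Put $z_1=\eta^{-1/4}$. By rounding the corners of $\min\{\alpha,\ \eta^{-1}+\frac19(z-3z_1)_+^2\}$, choose a smooth function $a(z)$ such that, with $U(z)=\int_0^za^{-1}$,
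\[
a=\eta^{-1}\text{ for }z\le3z_1\ ,\qquad a=\alpha\text{ where }U\ge6\sqrt\eta\ ,\qquad a\le\eta^{-1}+z^2\ ,\qquad 0\le a'\le\sqrt a\ ,\qquad |a''|\le a\ .
\]
Choose a smooth nondecreasing $\zeta(z)$ which vanishes where $U\le3\tau$ and exceeds $\alpha$ where $U\ge4\tau$. Choose a smooth $\chi(z)\in[0,1]$ supported in $[z_1,2z_1]$ and equal to $1$ on $[z_1+1,2z_1-1]$. On a graph, these functions are evaluated at $z=w$. We put $u=U(w)$, which will play the role of time for mean curvature flow.

The unknowns are two functions $w$ and $\phi$ on $M$. Write $\tilde H=a(V-\phi)$. Let $F$ and $p$ be the values that correspond, as in Section 2.2, to $\Psi=\max\{\tilde H-\beta,\,n-1\}$. Define
\begin{equation}\label{S}
S=\tfrac12\big|A-F(g_N-Y\otimes Y)\big|^2+\tfrac12p^2+Fp+\tfrac14\beta\tilde H\ .
\end{equation}
Since $0\le g_N-Y\otimes Y\le g_N$, whenever $\tilde H\ge0$ we have
\begin{equation}\label{Sbounds}
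S\ge pA_{\max}+\tfrac14\beta\tilde H\ ,\qquad S\ge\tfrac14\beta\tilde H\ ,\qquad S\ge\frac{H^2}{4n}-\frac n2\ .
\end{equation}
Fix $C_1=2n+1+\max|\ric|$. For $b\in[0,1]$, consider the system
\begin{align}
H&=a(V-\phi)-\zeta\ , & w&=0\ \text{ on }\partial M\ ,\label{eq1}\\
\Delta\phi&=\Big[S+C_1-b\chi\big(|A|^2+\ric(\nu,\nu)+C_1\big)\Big]\phi\ , & \phi&=\eta^2\ \text{ on }\partial M\ .\label{eq2}
\end{align}
When $\phi=\zeta=0$ and $a$ is constant, \eqref{eq1} describes a translating solution of mean curvature flow. The term $\zeta$ serves only to bound the height.

Put $S_b=S+(1-b\chi)(|A|^2+\ric(\nu,\nu)+C_1)\ge S$. Subtracting \eqref{eq2} from the last identity in \eqref{graph} gives
\begin{equation}\label{jacobi}
\Delta(V-\phi)=Y(H)-\big(|A|^2+\ric(\nu,\nu)\big)(V-\phi)-S_b\phi\ .
\end{equation}
Let ${\mathcal L}=\Delta-(a+2a'/a)Y$. Substituting $V-\phi=\tilde H/a$ into \eqref{jacobi}, we find
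\[
{\mathcal L}\tilde H=-\big(|A|^2+\ric(\nu,\nu)\big)\tilde H-aS_b\phi-a\zeta'|Y|^2-\Big(a\,(1/a)''|Y|^2+\frac{a'}aVH\Big)\tilde H\ .
\]
Here $a(1/a)''\ge-1$, and $H=\tilde H$ wherever $a'\ne0$. Hence, when $0\le\phi\le V$,
\begin{equation}\label{LH}
{\mathcal L}\tilde H\le-|A|^2\tilde H-aS\phi+C\tilde H\ .
\end{equation}
From \eqref{graph} and \eqref{eq1} we also obtain
\begin{equation}\label{Lu}
{\mathcal L}u\le-|Y|^2-VH/a=-(1-V\phi)+V\zeta/a\ .
\end{equation}

\begin{proposition}\label{exist}
There is a connected set ${\mathcal C}\subset[0,1]\times C^1(M)\times C^0(M)$ of classical solutions $(b,w,\phi)$ of \eqref{eq1}, \eqref{eq2} which meets both $b=0$ and $b=1$. Each of them satisfies
\[
0\le u<4\tau\ ,\qquad 0<\phi<V\ ,\qquad \tilde H\ge H_1e^{-\lambda u}\ .
\]
\end{proposition}

The proof is in the Appendix. From now on a \emph{solution} means an element of ${\mathcal C}$. By \eqref{tau} we have $\tilde H\ge\Psi(c)+\beta>n-1+\beta$, so solutions are smooth. We also have
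\begin{equation}\label{grad}
V\ge1/a\ ,\qquad |\nabla^gu|\le\tilde H\,|\nabla^gu|\le V|\nabla^gw|\le1\ .
\end{equation}

\subsection{Barriers}
Let $d$ be the $g$-distance to $\partial M$.

\begin{lemma}\label{barriers}
Every solution has the following properties.
\begin{enumerate}
\item[(i)] $\phi\le e^{2z_1-w}$ on $\{w\ge2z_1\}$, and $a\phi\le1$ on $\{w\le z_1/2\}$.
\item[(ii)] $d\le C\eta$ on $\{w\le1\}$.
\item[(iii)] If $b=0$, then $d\le C\tau$ on $\{u\le\tau\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $b\chi=0$ we have $\Delta\phi=(S+C_1)\phi$. By \eqref{graph} and \eqref{Sbounds},
\[
\Delta e^{\pm w}\le(1+|H|)e^{\pm w}\le(S+C_1)e^{\pm w}\ .
\]
The maximum principle gives $\phi\le e^{2z_1-w}$ on $\{w\ge2z_1\}$ and $\phi\le\eta^2+e^{w-z_1}$ on $\{w\le z_1\}$. This proves (i). If $b=0$, it gives $\phi\le\eta^2e^{-w}$, and hence $a\phi\le1$, on all of $M$.

For (ii) let $z_*=z_1/2$, and for (iii) define $z_*$ by $U(z_*)=2\tau$. In both cases $a\phi\le1$ and $\zeta=0$ on $\{w\le z_*\}$. Fix a smooth function $\hat d\ge d$ which vanishes on $\partial M$. On $\{w\le z_*\}$ we have $|{\mathcal L}\hat d|\le C$ by \eqref{ambient}, ${\mathcal L}u\le-\frac12$ by \eqref{Lu}, and ${\mathcal L}e^w\le0$. Therefore $\hat d\le C(u+e^{w-z_*})$ there. This gives (ii). It also gives (iii), since in that case $z_*-w\ge\tau/\eta$ on $\{u\le\tau\}$.
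\end{proof}

We say that $\Theta_0$ \emph{extends over} a set containing $\partial M$ if it is the restriction of a continuous map from that set to $X$. We take $\tau$ so small that the set in (iii) lies in a collar of $\partial M$. Thus, when $b=0$, the map $\Theta_0$ extends over $\{u\le\tau\}$.

\subsection{The scalar curvature of the graph}
The hypothesis on $R_g$ is used only in the next proposition.

\begin{proposition}\label{psc}
For a solution with $b=1$, the map $\Theta_0$ does not extend over $\{u\le\tau\}$.
\end{proposition}

\begin{proof}
We work in the region $z_1+1\le w\le2z_1-1$, which lies in $\{u\le\tau\}$. There $a=1/\eta$, $\chi=1$ and $H=\tilde H\le1/\eta$. By the Gauss equation, \eqref{eq2} becomes
\[
-\Delta\phi+\tfrac12R_N\phi=Q\phi\ ,\qquad Q=\tfrac12\big(R+H^2+|A|^2\big)-S\ .
\]
Expand \eqref{S}, using $|g_N-Y\otimes Y|^2=n-1+V^4$. With $H=\Psi+\beta$ and \eqref{Psiid}, this gives
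\begin{align*}
Q&=\tfrac12\big(R+n(n-1)\big)+\beta\Psi+\tfrac12\beta^2+\beta F-\tfrac14\beta H-FA(Y,Y)-\tfrac12F^2V^4\\
&\ge\tfrac14\beta H-FA(Y,Y)-\tfrac12V^2\ .
\end{align*}
Let $\psi$ be supported in the region, and put $Z=\nabla\psi-\psi\nabla\log\phi$. Then
\[
\int_N\big(|\nabla\psi|^2+\tfrac12R_N\psi^2\big)=\int_N\big(|Z|^2+Q\psi^2\big)\ .
\]
Since $V=\phi+\eta H$, we have $A(Y,Y)=Y(\phi)+\eta Y(H)$. For the first term, $\phi<V$ gives
\[
|Y(\phi)|\psi^2\le\phi|\psi|\big(|Z|+|\nabla\psi|\big)\le|Z|^2+\tfrac12|\nabla\psi|^2+\tfrac34V^2\psi^2\ .
\]
For the second, regard $F$ as a function of $H$ and let ${\mathcal F}(H)=\int_0^HF$. Since $F\le(n-1)/(H-\beta)$ for large $H$, we have ${\mathcal F}\le C\log(1/\eta)$. As $\dv Y=-VH$, integration by parts gives
\[
\Big|\int_N\eta FY(H)\psi^2\Big|\le C\eta\log(1/\eta)\int_N\big(|\nabla\psi|^2+H\psi^2\big)\ .
\]

Put $L=L(\beta/4)+1$. The region contains disjoint bands $B=\{z\le w\le z+L\}$ with regular boundary values, and their number tends to infinity as $\eta\to0$. The integral $v=\int_BV$ is the $g$-volume of the projection of $B$. We may therefore choose $B$ so that $v\to0$ as $\eta\to0$. Embed $M$ isometrically in a Euclidean space, and apply the Michael-Simon inequality \cite{MS} to $\psi^2$ on $N$. For $\psi$ supported in $B$,
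\[
\int_NV^2\psi^2\le v^{1/n}\,\|\psi^2\|_{L^{n/(n-1)}}\le Cv^{1/n}\int_N\big(|\nabla\psi|^2+H\psi^2\big)\ .
\]
For small $\eta$, these estimates and $H\ge1$ yield
\[
\int_B\big(4|\nabla\psi|^2+R_N\psi^2\big)\ge\frac\beta4\int_B\psi^2\ .
\]
If $\Theta_0$ extended over $\{u\le\tau\}$, the extension would have nonzero degree on $\{w=z\}$, which is homologous to $\partial M$. The two sides of $B$ are at distance at least $L$ in $N$. This contradicts Lemma \ref{band}.
\end{proof}

\section{Extension of the boundary map}

\subsection{A supersolution for the Bochner formula}
Put
\[
\hat a=a+\frac{2a'}a+\frac{2\lambda}a\ ,\qquad f=\int_0^w\hat a\ ,\qquad \hat{\mathcal L}=\Delta-\hat aY=e^f\dv(e^{-f}\nabla\,\cdot\,)\ .
\]
For small $\eta$ we have $0\le\hat a-a\le3a^{-1/2}$ and $\hat a'\ge-3$. On $\{u\le3\tau\}$, where $H=\tilde H$, define
\[
k=\Psi^{-1}(H-\beta)\ ,\qquad G=e^{\lambda u}k\ .
\]
Then $c\le G\le e^{3\lambda\tau}H$.

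\begin{lemma}\label{super}
On $\{u\le3\tau\}$ there is a function $P$ such that
\[
\ric_N+\nabla^2f\ge-Pg_N\ ,\qquad \hat{\mathcal L}G\le-(P+1)G\ .
\]
\end{lemma}

\begin{proof}
We have $\nabla^2f=\hat a'\,Y\otimes Y-\hat aVA$ and $H-\hat aV=-a\phi-(\hat a-a)V$. The Gauss equation gives $\ric_N\ge HA-(|A|^2+C)g_N$. So the first inequality holds with
\[
P=|A|^2+a\phi A_{\max}+3a^{-1/2}|A|+C\ .
\]
Since $\Psi^{-1}$ is concave and $k\Psi'(k)=p$, we have ${\mathcal L}k/k\le{\mathcal L}H/p$. From $H=(n-1)F+p+\beta$ and $k\ge c$ we get $1+\beta/H\le H/p\le C$. Thus \eqref{LH} and \eqref{Sbounds} give
\[
\frac{{\mathcal L}k}k\le-|A|^2-\frac{\beta|A|^2}H-a\phi A_{\max}-\frac{\beta a\phi}4+C\ .
\]
The term $2\lambda/a$ in $\hat a$ was chosen so that
\[
\frac{\hat{\mathcal L}G}G=\frac{{\mathcal L}k}k+\lambda{\mathcal L}u-\lambda^2|\nabla u|^2\le\frac{{\mathcal L}k}k-\lambda(1-V\phi)\ .
\]
If $\eta\le\beta/4\lambda$, then $\lambda(1-V\phi)+\frac14\beta a\phi\ge\lambda$. Since $H\le a$, we also have $3a^{-1/2}|A|\le\beta|A|^2/H+3/\beta$. Hence $\hat{\mathcal L}G/G\le-P+C-\lambda$, and we take $\lambda\ge C+1$.
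\end{proof}

\subsection{The area of essential annuli}
We now fix $\eta$ and consider solutions with $\alpha=\alpha_j\to\infty$. By \eqref{grad}, after passing to a subsequence, the functions $u_j$ converge uniformly to a $1$-Lipschitz function $u_\infty$.

\begin{proposition}\label{annuli}
Let $6\sqrt\eta<t<3\tau$, and let $\Theta_*$ be an extension of $\Theta_0$ over $\{u_\infty\le t\}$. Let $\Sigma\subset\{u_\infty<t\}$ be a compact smooth annulus, with $u_\infty\le t_1$ on one boundary circle and $u_\infty\ge t_2>t_1$ on the other. If $\Theta_*$ maps these circles to noncontractible loops, then
\[
\ell\,(t_2-t_1)\le e^{3\lambda\tau}\area(\Sigma)\ .
\]
\end{proposition}

\begin{proof}
Choose $6\sqrt\eta<t'<t''<t'''<t$ with $\Sigma\subset\{u_\infty<t'\}$. Choose a smooth compact domain $D$ with $\{u_\infty\le t'''\}\subset D\subset\{u_\infty<t\}$. Since $u_\infty\le d$, after a homotopy we may assume that $\Theta_*$ is smooth on $D$ and constant along the normal geodesics in the collar $\{d\le\sqrt\eta\}$. We take $j$ large and mostly omit it from the notation. The letter $C_*$ denotes constants which may depend on all these choices but not on $j$. Define $z_j$ by $U(z_j)=t''$.

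Give $D$ the metric $g_N$. By Hamilton's theorem \cite{Hamilton}, applied to the metric $e^{-2f/(n-2)}g_N$, there is a smooth map $\Theta:D\to X$ with $\hat{\mathcal L}\Theta=0$ which is homotopic to $\Theta_*$ relative to $\partial D$. We will show that $\|d\Theta\|\le(1+o(1))G$ on $\{u\le t'\}$ as $j\to\infty$.

\smallskip\noindent\emph{Step 1: a crude energy bound.}
Let $\delta(x)$ be the length of the geodesic from $\Theta_*(x)$ to $\Theta(x)$ in the class given by the homotopy. Compare differentials by parallel transport along this geodesic. Since $X$ is nonpositively curved, the first and second variation formulas give
\begin{equation}\label{delta}
|\nabla\delta|\le|d\Theta-d\Theta_*|\ ,\qquad \hat{\mathcal L}\delta\ge-|\hat{\mathcal L}\Theta_*|\ ,\qquad \tfrac12\hat{\mathcal L}\delta^2\ge|d\Theta-d\Theta_*|^2-\delta|\hat{\mathcal L}\Theta_*|\ ,
\end{equation}
the first two where $\delta>0$. By \eqref{ambient}, $|\hat{\mathcal L}\Theta_*|\le C_*\alpha$. Also $\hat{\mathcal L}w=-\hat a|Y|^2-VH\le-1$. The maximum principle gives $\delta\le C_*\alpha w\le C_*\alpha^2$.

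Multiply the last inequality in \eqref{delta} by the square of a cutoff function of $w$ supported in $[z_j-1,z_j+2]$, and integrate by parts on $N$. The volume of $N$ is at most $C\alpha$, by \eqref{grad}. We obtain
\begin{equation}\label{crude}
\int_{\{z_j\le w\le z_j+1\}}|d\Theta|^2\le C_*\alpha^7\ .
\end{equation}

\smallskip\noindent\emph{Step 2: the upper boundary has no influence.}
At a point where $d\Theta\ne0$, choose unit vectors $e$ and $\xi$ with $d\Theta(e)=\|d\Theta\|\,\xi$, and extend both by radial parallel transport. The function $\langle d\Theta(e),\xi\rangle$ touches $\|d\Theta\|$ from below. Since $X$ is nonpositively curved, the Bochner formula at that point gives
\[
\hat{\mathcal L}\langle d\Theta(e),\xi\rangle\ge(\ric_N+\nabla^2f)(e,e)\,\|d\Theta\|\ .
\]
So $\hat{\mathcal L}\|d\Theta\|\ge-P\|d\Theta\|$ in the barrier sense, and therefore weakly. By Lemma \ref{super}, the ratio $q=\|d\Theta\|/G$ satisfies
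\[
\dv(\rho\nabla q)\ge\rho q\ ,\qquad\text{where }\rho=G^2e^{-f}\ .
\]
Put $q_0=\max_{\partial M}q$ and $\tilde q=(q-q_0)_+$. Test with $\vartheta(w)^2\tilde q$, where $\vartheta$ decreases from $1$ at $z_j$ to $0$ at $z_j+1$. Using \eqref{crude}, we get
\[
\int_{\{w\le z_j\}}\rho\tilde q^2\le\int\rho\,|\nabla\vartheta|^2\tilde q^2\le C_*\alpha^7e^{-f|_{w=z_j}}\ .
\]
On $\{u\le\frac12(t'+t'')\}$ we have $f|_{w=z_j}-f\ge\frac12\alpha^2(t''-t')$. Thus the $L^2$ norm of $\tilde q$ on this set is ${\mathcal O}(e^{-\epsilon\alpha^2})$ for some $\epsilon>0$.

The function $\tilde q$ is a subsolution which vanishes on $\partial M$. On a $g$-ball of radius $\alpha^{-2}$ the oscillation of $f$ is bounded, and the ratio of the ellipticity constants of $\dv(\rho\nabla\,\cdot\,)$ is at most a power of $\alpha$. The constant in Moser's local boundedness estimate grows at most like a power of this ratio. Therefore
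\begin{equation}\label{qbound}
q\le q_0+o(1)\qquad\text{on }\{u\le t'\}\ .
\end{equation}

\smallskip\noindent\emph{Step 3: $q_0\le1$.}
By Lemma \ref{barriers}, on $\{w\le1\}$ we have $d\le C\eta$ and $a\phi\le1$. Hence $|\hat{\mathcal L}\Theta_*|\le C$ and $\hat{\mathcal L}u\le-\frac12$ there, with $C$ independent of the extension.

Join a point of $\{w\le1\}$ to $\partial M$ by a normal geodesic of $g$. Along it $u\le d\le C\eta$, so $a=1/\eta$ and $G\le2/\eta$. By \eqref{grad}, its lift to $N$ has length at most $C$. As $\Theta_*$ is constant along it, \eqref{qbound} shows that $\delta\le C(q_0+1)/\eta$ on $\{w\le1\}$. Since $\hat{\mathcal L}e^{w/2\eta}\le0$, the maximum principle improves this to
\[
\delta\le Cu+\frac{C(q_0+1)}\eta\cdot\frac{e^{w/2\eta}-1}{e^{1/2\eta}-1}\qquad\text{on }\{w\le1\}\ .
\]
Both sides vanish on $\partial M$. Differentiating there gives $\|d\Theta-d\Theta_*\|\le C\eta(1+q_0)$. Hence
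\[
c\,q_0\le\max\|d\Theta_0\|+C\eta(1+q_0)\ ,
\]
and $q_0\le1$ for small $\eta$.

\smallskip\noindent\emph{Step 4: the area.}
We now have $\|d\Theta\|\le(1+o(1))e^{3\lambda\tau}H$ over $\Sigma$. For almost every $s$ between $t_1+o(1)$ and $t_2-o(1)$, the level set $\Sigma\cap\{u=s\}$ contains a circle homotopic to the boundary circles. This circle lifts isometrically to $N$, and its image under $\Theta$ has length at least $\ell$. By the coarea formula and \eqref{grad},
\[
\ell\,(t_2-t_1-o(1))\le(1+o(1))e^{3\lambda\tau}\int_\Sigma H\,|\nabla^gu|\le(1+o(1))e^{3\lambda\tau}\area(\Sigma)\ .\qedhere
\]
\end{proof}

\subsection{Passing the singularities}

\begin{proposition}\label{improve}
If $\alpha$ is large enough, then every solution has the following property. If $\Theta_0$ extends over $\{u\le\tau\}$, then it extends over $\{u\le2\tau\}$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples with $\alpha_j\to\infty$ and $u_j\to u_\infty$ uniformly. Let $t_*$ be the supremum of those $t$ for which $\Theta_0$ extends over $\{u_\infty\le t\}$. Then $\tau\le t_*\le2\tau$.

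\smallskip\noindent\emph{The limit flow.}
Where $6\sqrt\eta<u_j<3\tau$, equation \eqref{eq1} reads, with all derivatives taken in $g$,
\[
-\Delta u_j+\frac{\nabla^2u_j(\nabla u_j,\nabla u_j)}{\alpha_j^{-2}+|\nabla u_j|^2}=1-\alpha_j\phi_j\sqrt{\alpha_j^{-2}+|\nabla u_j|^2}\ .
\]
In this region $w_j\ge\alpha_j(u_j-6\sqrt\eta)$. By Lemma \ref{barriers}(i), the right side tends to $1$ locally uniformly on $\{6\sqrt\eta<u_\infty<3\tau\}$. So on this set $u_\infty$ is a viscosity solution of the arrival time equation for mean curvature flow \cite[Section 7]{ES}. By uniqueness of level set flow \cite{Ilmanen1}, the compact sets
\[
K_t=\{u_\infty\ge t\}\ ,\qquad 6\sqrt\eta<t<3\tau\ ,
\]
move by level set flow in the interior of $M$. They are mean convex because $u_\infty$ is continuous. Hence Theorem \ref{white} applies.

\smallskip\noindent\emph{Local statements.}
For small $r>0$, fix an extension $\Theta_r$ over $\{u_\infty\le t_*-r^2/2\}$, and put
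\[
E_r=\{\dist(\cdot\,,K_{t_*-3r^2})\ge r\}\ \subset\ E_r'=\{\dist(\cdot\,,K_{t_*-2r^2})\ge r/2\}\ .
\]
We claim that there are $L_1$ and $L_2$ such that the following hold for all small $r$ and all $x$ with $u_\infty(x)\le t_*$.
\begin{enumerate}
\item[(a)] $E_r$ meets the ball $B(x,L_1r)$.
\item[(b)] Any two points of $E_r\cap B(x,(L_1+2)r)$ are joined by a path in $E'_r\cap B(x,L_2r)$.
\item[(c)] $\Theta_r$ maps every loop in $E_r'\cap B(x,(L_2+2)r)$ to a contractible loop.
\end{enumerate}
We prove these in turn by contradiction. In each case take a sequence of counterexamples $(x_i,r_i)$ with $r_i\to0$, letting $L_1\to\infty$ for (a) and $L_2\to\infty$ for (b). Rescale about $(x_i,t_*)$. The limit is not all of spacetime, since $u_\infty(x_i)\le t_*$. If it is empty, then balls of any fixed rescaled radius eventually lie in $E_{r_i}$, and all three statements are clear. So let $K'_s$ be the limit flow of Theorem \ref{white}.

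A point at distance greater than $2$ from $K'_{-3}$ gives points of $E_{r_i}$ at bounded rescaled distance from $x_i$. This proves (a).

For (b), the two points subconverge to points at distance at least $1$ from $K'_{-2}$. The set $\{\dist(\cdot\,,K'_{-2})>3/4\}$ is open and connected. A compact path in it lies in the rescaled $E'_{r_i}$ for large $i$. This proves (b).

For (c), the rescaled loops lie in a fixed compact subset of $\R^n\setminus K'_{-1}$. Every compact subset of $\R^n\setminus K'_{-1}$ lies in the rescaled domain of $\Theta_{r_i}$ for large $i$. So (c) holds if $\R^n\setminus K'_{-1}$ is simply connected. Otherwise $K'_{-1}=\R^{n-2}\times D_{-1}$ with $D_{-1}$ compact, and it suffices to check (c) on a generator of the fundamental group.

The earlier slices are convex and contain $K'_{-1}$, so they are products $\R^{n-2}\times D_s$. The sets $D_s$ decrease to $D_{-1}$, so they are compact for $s$ slightly less than $-1$. Their boundaries move by curve shortening. Fix two such times $s_1<s_2<-1$. The planar annulus between $\partial D_{s_1}$ and $\partial D_{s_2}$ has area $2\pi(s_2-s_1)$, and each of its boundary circles is a generator.

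By smooth convergence, the corresponding annulus in $M$ has area $(2\pi(s_2-s_1)+o(1))r_i^2$. On its boundary circles $u_\infty$ equals $t_*+(s_1+o(1))r_i^2$ and $t_*+(s_2+o(1))r_i^2$. If $\Theta_{r_i}$ mapped the generator to a noncontractible loop for infinitely many $i$, Proposition \ref{annuli} would give $\ell\le2\pi e^{3\lambda\tau}$. This contradicts \eqref{tau}, and proves (c).

\smallskip\noindent\emph{The extension.}
Fix a small $r$, and triangulate $M$ by simplices of diameter less than $r$. Let $\Pi$ be the union of the closed $n$-simplices that meet $\{u_\infty\le t_*\}$. By (a), assign to each vertex $v$ of $\Pi$ a point of $E_r$ within $(L_1+1)r$ of $v$. By (b), assign to each edge a path in $E_r'$ which joins the points assigned to its ends and stays within $(L_2+1)r$ of each end. Vertices and edges in $\partial M$ are assigned to themselves.

Composition with $\Theta_r$ defines a map from the $1$-skeleton of $\Pi$ to $X$, which agrees with $\Theta_0$ on $\partial M$. On the higher simplices of $\partial M$ we use $\Theta_0$. The map extends over the remaining $2$-simplices by (c), and then over all of $\Pi$ because $X$ is aspherical. But $\Pi$ is a neighbourhood of $\{u_\infty\le t_*\}$, so it contains $\{u_\infty\le t\}$ for some $t>t_*$. This contradicts the definition of $t_*$.
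\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem is false, and choose the parameters as above. Call a solution \emph{good} if $\Theta_0$ extends over $\{u\le\tau\}$. If two solutions satisfy $|u-u'|\le\tau$, then $\{u'\le\tau\}\subset\{u\le2\tau\}$. By Proposition \ref{improve}, if one of them is good then so is the other. Thus the good solutions form an open and closed subset of the connected set ${\mathcal C}$.

Solutions with $b=0$ are good, by Lemma \ref{barriers}(iii). Solutions with $b=1$ are not, by Proposition \ref{psc}. This contradicts Proposition \ref{exist}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $X$ to be $\partial M$ dilated by $2\pi/\sigma$, and take $\Theta_0$ to be the identity. If $R_g\ge0$, apply the result to $\epsilon^2g$. This gives $\min H_{\partial M}\le\epsilon\Psi(2\pi/\epsilon\sigma)$, and we let $\epsilon\to0$.
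\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
Let $\bar\mu$ be the average of $\mu$, and solve $\Delta_\gamma v=\frac12(\mu-\bar\mu)$. Truncate $M$ along the hypersurface $\Sigma_\epsilon=\{x=\epsilon+\epsilon^{n-1}v\}$. By \eqref{APE}, we have $\tr_{h_x}\partial_xh_x=x^{n-1}\mu+{\mathcal O}(x^n)$. The conformal transformation law for mean curvature then gives
\[
H_{\Sigma_\epsilon}=n-1+\epsilon^n\big(\Delta_\gamma v-\tfrac12\mu\big)+{\mathcal O}(\epsilon^{n+1})=n-1-\tfrac12\bar\mu\,\epsilon^n+{\mathcal O}(\epsilon^{n+1})\ .
\]
The projection from $\Sigma_\epsilon$ to conformal infinity, equipped with the metric $(2\pi/\sigma)^2\gamma$, has Lipschitz constant $k_\epsilon=(2\pi/\sigma)\epsilon(1+o(1))$. By \eqref{Psismall},
\[
\Psi(k_\epsilon)=n-1+\tfrac12\Big(\frac{4\pi}{n\sigma}\Big)^n\epsilon^n+o(\epsilon^n)\ .
\]
If \eqref{massbound} failed, we would have $\min H_{\Sigma_\epsilon}>\Psi(k_\epsilon)$ for small $\epsilon$.

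If there is an inner boundary, double the truncated manifold across it. The doubled metric is $C^2$, since that boundary is totally geodesic. Smooth it and dilate it slightly, keeping both $R\ge-n(n-1)$ and the strict inequality. Pass to the orientation cover if necessary. Each boundary component now covers $\Sigma_\epsilon$. Choose one, and let $X$ be the corresponding cover of conformal infinity, with the metric $(2\pi/\sigma)^2\gamma$. Let $\Theta_0$ be the projection on the chosen component and constant on the others. This contradicts Theorem \ref{main}.
\end{proof}

\section{Conclusions}

\noindent Woolgar \cite[Section 4]{Woolgar} suggested that the conjecture might fail in higher dimensions through the binding energy of many spherical horizons. Theorem \ref{mass} excludes this for $n\le7$, along with every other mechanism that depends on bulk topology. It also supplies, in these dimensions, the standing assumption of the conditional theorem on minimizers in \cite[Theorem 1.2]{Woolgar}.

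Two questions are not settled here. The first is the case $n\ge8$. The dimension enters only through Theorem \ref{white} and through the regularity of the hypersurface used in Lemma \ref{band}. The second is the case of equality. Our argument starts from a strict inequality, so it does not show that a minimizer of arbitrary topology is a geon. Under the extension hypothesis this is proved in \cite{BH2}.

\appendix
\section{Proofs of Proposition \ref{exist} and Lemma \ref{band}}

\begin{proof}[Proof of Proposition \ref{exist}]
On the right sides of \eqref{eq1} and \eqref{eq2}, including in $\tilde H$, replace $\phi$ by
\[
\hat\phi=\max\{0,\min\{\phi,V\}\}\ .
\]
Allow any constant boundary value for $\phi$ in $[0,\eta^2]$. Fix $0<\varsigma<1$. We first estimate the $C^{2,\varsigma}$ solutions of this truncated system.

\smallskip\noindent\emph{Height.}
Where $\phi<0$ the function $\phi$ is harmonic, and where $w<0$ we have $H\ge0$. Hence $\phi\ge0$ and $w\ge0$. At an interior maximum of $w$ we have $H\ge0$, so $\zeta\le\alpha$ there. Thus $u<4\tau$ and $\zeta\le a$ everywhere.

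\smallskip\noindent\emph{Boundary gradient.}
Put $\epsilon=\frac13(\min H_{\partial M}-H_2)$. Consider the graph of the increasing function $\bar w(d)$ with $\bar w(0)=0$ whose normal has vertical component $\bar V=\eta H_2-\epsilon\bar w$. It becomes vertical at height $\eta H_2/\epsilon$, over a distance $d_1={\mathcal O}(\eta^2)$ from $\partial M$. Let $H_d$ be the mean curvature of the level sets of $d$. For small $\eta$, the mean curvature of this graph is
\[
\sqrt{1-\bar V^2}\,H_d-\epsilon>H_2\ge\bar V/\eta\ .
\]
The same holds for the translates $\bar w(d+s)$, defined for $0\le d\le d_1-s$. These lie strictly above $w$ when $s$ is near $d_1$. Decrease $s$ towards $0$. A first contact with $w$ at some $s>0$ cannot occur on $\partial M$ or along the vertical edge. It cannot occur elsewhere, because $H\le V/\eta$ at these heights. Hence $0\le w\le\bar w(d)$ near $\partial M$, and $V\ge\eta H_2$ on $\partial M$.

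\smallskip\noindent\emph{Removal of the truncation.}
The open set $\{\phi>V\}$ stays away from $\partial M$. On it $H=-\zeta$, and the computation of \eqref{jacobi} gives $\Delta(V-\phi)=-\zeta'|Y|^2-S_bV\le0$. So this set is empty, and $\hat\phi=\phi$. Elliptic regularity now gives $w\in C^4$, and \eqref{LH} applies. On $\partial M$ we have $\tilde H\ge H_2-\eta\ge H_1$. By the strong maximum principle $\tilde H>0$. Likewise $\phi>0$ if its boundary value is positive.

\smallskip\noindent\emph{The lower bound for $\tilde H$.}
Suppose that $\log\tilde H+\lambda u$ has an interior minimum less than $\log H_1$. At that point \eqref{LH}, \eqref{Sbounds} and \eqref{Lu} give
\[
0\le C-\tfrac14\beta a\phi-\lambda(1-V\phi-V)\ .
\]
If $\phi\le\frac14$ there, then $V\le\phi+\eta H_1\le\frac13$, and the right side is at most $C-\lambda/2<0$. If $\phi\ge\frac14$, the right side is at most $C+\lambda-\beta/16\eta<0$. Either case is impossible, so $\tilde H\ge H_1e^{-\lambda u}$.

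\smallskip\noindent\emph{Compactness.}
We have $V\ge1/\alpha$ and $|H|\le\alpha$. The H\"older gradient estimates and $L^q$ estimates of \cite[Chapters 9 and 13]{GT} bound $w$ in $W^{2,q}$ for every finite $q$. The right side of \eqref{eq2} is then bounded in every $L^q$, so $\phi$ is bounded in $W^{2,q}$. Schauder estimates bound both functions in $C^{2,\varsigma}$, uniformly in $b$.

\smallskip\noindent\emph{Degree.}
Given $(w,\phi)\in C^{1,\varsigma}\times C^\varsigma$, let $w^*$ solve the linear Dirichlet problem obtained by freezing the coefficients and the right side of the truncated equation \eqref{eq1}. Then let $\phi^*$ solve the Poisson problem on the graph of $w^*$ whose right side is that of the truncated equation \eqref{eq2}, evaluated at $(w^*,\phi)$. The map $(b,w,\phi)\mapsto(w^*,\phi^*)$ is continuous and compact. Its fixed points are the solutions just estimated.

At $b=0$ we deform this map in three stages. First reduce the boundary value of $\phi$ to zero. Next multiply the right side of \eqref{eq2} by a factor decreasing to zero. Throughout this stage $\phi\equiv0$ by the maximum principle, so the estimates persist. Finally multiply the right side of \eqref{eq1} by a factor decreasing to zero.

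The height and boundary gradient bounds persist in the last stage. For the interior gradient, consider an interior minimum of $\log V+\Lambda w$ at which $V\le\frac12$. There $\nabla V=-\Lambda VY$, so $Y(H)\le a'V$, and \eqref{graph} gives
\[
0\le a'+C_1-\tfrac34\Lambda^2+\Lambda\alpha\ .
\]
This is impossible for large $\Lambda$, so $V$ is bounded below.

The deformation ends at the zero map. Hence the Leray-Schauder degree on a large ball is $1$. The continuation theorem of Leray and Schauder \cite{LS} gives a connected set of fixed points that joins $b=0$ to $b=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{band}]
We may assume that $B$ is connected. Let $e^{\omega/2}$ be the first Dirichlet eigenfunction of $-4\Delta+R_B$. In the interior of $B$ we have $R_B-2\Delta\omega-|\nabla\omega|^2\ge\epsilon$.

Suppose that the two sides of $B$ are far apart in terms of $\epsilon$. Then there is a function $h$ on a smaller band, tending to $+\infty$ and $-\infty$ at its two sides, with $2|\nabla h|<h^2+\epsilon$. Minimize $\int_{\partial\Omega}e^\omega-\int_\Omega he^\omega$, renormalized in the usual way \cite{Gromov}. Since $n\le7$, this produces a smooth closed hypersurface $\Sigma$ homologous to $\partial_-B$, on which $H+\partial_\nu\omega=h$.

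The second variation formula and the Gauss equation give, for all $\psi\not\equiv0$,
\[
0<\int_\Sigma e^\omega\Big(|\nabla\psi|^2+\big(\tfrac12R_\Sigma-\Delta_\Sigma\omega-\tfrac12|\nabla^\Sigma\omega|^2\big)\psi^2\Big)\ .
\]
Substituting $\psi=e^{-\omega/2}\varphi$ and completing the square yields $\int_\Sigma(4|\nabla\varphi|^2+R_\Sigma\varphi^2)>0$. So every component of $\Sigma$ admits a metric of positive scalar curvature. Some component $\Sigma_0$ maps to the target with nonzero degree.

If the target is a torus, this contradicts \cite{SY1}. If $n=3$, it contradicts the Gauss-Bonnet theorem. In the remaining case we argue as in \cite[Section 12]{GL}. The inverse of the exponential map of the universal cover of the target does not increase distances. Use it to pull back wide tubular neighbourhoods of tori $T^{n-2}\subset\R^{n-1}$ to a cover of $\Sigma_0$. This gives arbitrarily wide bands, with a fixed positive lower bound on scalar curvature, which map to $T^{n-2}$ with nonzero degree on one side. That contradicts the torus case.
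\end{proof}

\end{document}
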